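\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\BUf}{\mathrm{BU}_{\mathrm{free}}}
\newcommand{\HQ}{\mathrm{H10}(\mathbb{Q})}
\newcommand{\uX}{\underline{X}}
\newcommand{\uY}{\underline{Y}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[Borsuk--Ulam problems and rational points]
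{Computational topology of Borsuk--Ulam problems\\
and Hilbert's tenth problem over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite group $G$ and every real $G$-module $V$ we classify
the problem of deciding whether a finite $G$-complex has an equivariant
map to the sphere $S(V)$. The problem is decidable or it is equivalent
to Hilbert's tenth problem over $\Q$, and a condition on Sylow subgroups
says which alternative applies. In particular, the $\Z/2$-index is
computable if and only if the solvability of polynomial equations in
rational numbers is decidable. The proof reduces the obstructions of all
orders to one quadratic system for cochains and a computable congruence
condition. The actions need not be free and the dimension is not
restricted. For the $\mathbb{D}_8$-module $W^{\oplus j}$ associated with
equipartitions of $j$ masses by two hyperplanes, the problem is
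decidable for even $j$ and equivalent to Hilbert's tenth problem over
$\Q$ for odd $j$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Effective obstruction theory}

The configuration space/test map scheme turns a problem of discrete
geometry into the question whether there is an equivariant map
\begin{equation}\label{eqn:map}
f : X\longrightarrow S(V).
\end{equation}
Here a finite group $G$ acts on a space $X$ of candidate solutions, and
$S(V)$ is the unit sphere of a real $G$-module. For equipartitions of
$j$ masses in $\mathbb{R}^d$ by two hyperplanes, $G$ is the dihedral
group $\mathbb{D}_8$ of order eight. It acts on $X=S^d\times S^d$ by
sign changes and the exchange of factors, and $V=W^{\oplus j}$, where
$W$ is the reduced permutation module on the four quadrants.

\v Zivaljevi\'c \cite{Z} studied the primary obstruction in this case.
He asked about the secondary one, and he proposed an effective
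obstruction theory for maps (\ref{eqn:map}) as a goal for computational
topology. The geometric side of his subject has since been re-examined
and extended in \cite{BFHZ}, and the conjecture of Ramos which guided it
has been disproved \cite{Sob,Fri}. Our subject is the algorithmic side.
We determine for which test spaces an effective obstruction theory can
be made complete, and we identify exactly what is needed for the
remaining ones.

\subsection{The Borsuk--Ulam problem}

Throughout, $G$ is a finite group, $V$ is a finite-dimensional
orthogonal $G$-module, and a \emph{$G$-complex} is a finite simplicial
complex with a simplicial action of $G$.

\begin{defn}
The input of the problem $\BU(G,V)$ is a $G$-complex $X$, and the
question is whether a continuous $G$-map (\ref{eqn:map}) exists. Its
restriction to free actions on $X$ is $\BUf(G,V)$. The \emph{index}
$\ind X$ of a free $\Z/2$-complex is the least $n$ for which $X$ has a
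$\Z/2$-map to $S^n$ with the antipodal action.
\end{defn}

\begin{prob}\label{prob:main}
For which pairs $(G,V)$ is $\BU(G,V)$ decidable? In particular, is the
index computable?
\end{prob}

The index is the basic invariant of topological combinatorics
\cite{Mat}. Vok\v r\'inek \cite{Vok} showed that it can be computed with
an error of at most one. Its exact computability is recorded as unknown
in the recent paper \cite{BDK}.

The answer involves Hilbert's tenth problem over the rationals, $\HQ$,
which asks whether a given polynomial in $\Z[t_1,t_2,\ldots]$ has a
rational zero. We call two decision problems \emph{equivalent} if there
are algorithms converting each instance of either problem into an
instance of the other with the same answer (many-one equivalence).

\section{New results}\label{sec:new}

\begin{thm}\label{thm:index}
For each even $n\geq 2$, the problem of deciding whether $\ind X\leq n$
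is equivalent to $\HQ$. This remains true for complexes of dimension at
most $2n$. The index is computable if and only if $\HQ$ is decidable.
\end{thm}

The bound $2n$ cannot be lowered, since below it there is a polynomial
time algorithm \cite{CKV}. Theorem~\ref{thm:index} is the first case of
a general classification, which needs one definition.

\begin{defn}\label{def:rigid}
A \emph{fixed subspace} of $V$ is a subspace $U=V^H$, where $H\leq G$.
Let $G_U=\{g\mid gU=U\}$. Given a prime $p$, replace $U$ by $U^P$, where
$P$ is a Sylow $p$-subgroup of $G_U$, and repeat until the subspace no
longer changes. The result is a fixed subspace $U_{(p)}$, unique up to
the action of $G$.

We call $U$ \emph{rigid} if, for some $p$, the space $U_{(p)}$ is zero
or is a line on which some element of $G$ acts as $-1$. We call $U$
\emph{quadratic} if $\dim U$ is odd and at least $3$.
\end{defn}

\begin{thm}\label{thm:main}
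Let $G$ be a finite group and $V$ a real $G$-module.
\begin{enumerate}
\item[(a)] If $V$ has a rigid quadratic fixed subspace, then $\BU(G,V)$
is equivalent to $\HQ$. Otherwise $\BU(G,V)$ is decidable.
\item[(b)] If $V$ itself is rigid and quadratic, then $\BUf(G,V)$ is
equivalent to $\HQ$. Otherwise $\BUf(G,V)$ is decidable.
\end{enumerate}
\end{thm}

For instance, $\BU(G,V)$ is decidable for every complex representation
of every finite group. All our algorithms come from the next theorem.
It refers to an explicit system $\Sigma(X)$ of equations
\[
\delta x=0,\qquad \delta y=x\cup x
\]
for invariant cochains on the strata of $X$
(Definition~\ref{def:system}). The theorem says that every obstruction
not expressed by these equations is a congruence.

\begin{thm}\label{thm:dioph}
There is an algorithm which, given $G$, a $G$-triangulation of $S(V)$
and a $G$-complex $X$, produces
\begin{enumerate}
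\item[(a)] an integer $N\geq 1$ and a set $R$ of solutions of
$\Sigma(X)$ modulo $N$, such that a $G$-map $X\to S(V)$ exists if and
only if $\Sigma(X)$ has an integer solution with residue in $R$;
\item[(b)] an integer polynomial which has a rational zero if and only
if a $G$-map $X\to S(V)$ exists.
\end{enumerate}
\end{thm}

For the test spaces of the equipartition problem we obtain the
following.

\begin{cor}\label{cor:dihedral}
The problem $\BU(\mathbb{D}_8,W^{\oplus j})$ is decidable if $j$ is even
and equivalent to $\HQ$ if $j$ is odd. Nevertheless, one algorithm
decides for all $d$ and $j$ whether there is a $\mathbb{D}_8$-map
$S^d\times S^d\to S(W^{\oplus j})$.
\end{cor}

The proofs are assembled in Section~\ref{sec:summary}.

\medskip\noindent
{\bf Caveat:} These results are unconditional, but we neither prove nor
use the undecidability of $\HQ$. What we show is that its undecidability
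is the same assertion as the non-computability of the index. Our
algorithms use exhaustive search, and we claim no useful bound on their
running time.

\begin{exmp}\label{ex:pgroup}
Let $G$ be a $p$-group and $V^G=0$. Then every fixed subspace $U$ is
rigid. Indeed, the pointwise and setwise stabilizers of $U_{(p)}$
coincide. This subgroup is therefore its own normalizer, so it is $G$,
and $U_{(p)}=0$. Lines are needed in Definition~\ref{def:rigid} for
groups such as $S_3\subset SO(3)$, where $\mathbb{R}^3$ is rigid only
because of the prime $3$.
\end{exmp}

\begin{exmp}
The test space of Tverberg type problems is $W_r^{\oplus d}$, where
$W_r$ is the reduced permutation module of $S_r$. For $d\geq 2$ it has a
rigid quadratic fixed subspace exactly when $d$ is odd and $r$ is even.
To see this, note that fixed subspaces correspond to partitions of
$\{1,\ldots,r\}$, with $b$ blocks giving dimension $d(b-1)$. There are
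no lines, and passing to $U_{(p)}$ preserves the parity of the dimension
for odd $p$. So only $p=2$ matters. In the last step a $2$-group must
permute at least two blocks transitively, which makes $r$ even.
Conversely, two blocks of size $r/2$ give a rigid subspace of dimension
$d$.
\end{exmp}

\begin{rem}
Every free $\Z/2$-complex is equivariantly homotopy equivalent to the
box complex of an explicit graph \cite{Cso}. Hence the index bound for
the chromatic number \cite{Mat} is also computable if and only if $\HQ$
is decidable.
\end{rem}

\section{Related results and background information}

\subsection{Algorithms in homotopy theory}

Brown \cite{Bro} proved that the homotopy groups of simply connected
finite complexes are computable. For free actions, \v Cadek, Kr\v c\'al
and Vok\v r\'inek \cite{CKV} decide the existence of equivariant maps in
the stable range, which for the target $S^n$ means $\dim X\leq 2n-1$.
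The closest predecessor of our algorithms is \cite{Vok}, which removes
the dimension bound for odd-dimensional spheres, again for free actions.
The principle that finite homotopy groups impose only periodic
conditions comes from that paper; see also Manin \cite{Man} for rational
H-spaces. We need periodicity on the solution set of a nonlinear system
and for arbitrary isotropy groups. We obtain it from profinite
completion in the sense of Artin and Mazur \cite{AM}.

\subsection{Diophantine equations and mapping degrees}

\v Cadek, Kr\v c\'al, Matou\v sek, Vok\v r\'inek and Wagner \cite{CKMVW}
encoded quadratic equations by Whitehead products, and deduced that the
\emph{extension} problem for maps to even-dimensional spheres is
undecidable. We use their encoding in Section~\ref{sec:encoding}. In an
extension problem the prescribed part of the map supplies constant terms
for the equations. A Borsuk--Ulam problem prescribes nothing, so its
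equations are homogeneous. This is why $\Q$ takes the place of $\Z$.

Equivariant self-maps of degree zero were used to remove obstructions by
Avvakumov, Karasev and Skopenkov \cite{AKS} and by Avvakumov and Kudrya
\cite{AK}. Appendix~I adapts their method to arbitrary fixed subspaces.
Lemma~\ref{lem:robinson} is a form of an argument of J.~Robinson
\cite{Rob}.

\section{Preliminaries, definitions, notation}

\subsection{Complexes and their strata}

We replace each $G$-complex by its barycentric subdivision. The vertices
of each simplex are then ordered, and $G$ preserves these orders. So the
complex is a $G$-simplicial set, and the stabilizer $G_\sigma$ fixes the
simplex $\sigma$ pointwise. Cochains are normalized and $\cup$ is the
Alexander--Whitney product. We write $Y$ for the given triangulation of
$S(V)$. In algorithms a fixed subspace $U$ is represented by the
subcomplex $S(U)\subset Y$.

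For a simplex $\sigma$ of $X$ put $V_\sigma=V^{G_\sigma}$. If $\tau$ is
a face of $\sigma$, then $V_\tau\subset V_\sigma$. Thus each fixed
subspace $U$ determines two subcomplexes,
\[
X_U=\{\sigma\mid V_\sigma\subset U\},\qquad
X'_U=\{\sigma\mid V_\sigma\subsetneq U\}.
\]
We have $Y_U=S(U)$, and every $G$-map $X\to Y$ sends $X_U$ into $S(U)$.

\subsection{Diagrams}

A \emph{diagram} $Z$ is a contravariant functor from the orbit category
of $G$ to simplicial sets. We write $Z(H)$ for $Z(G/H)$. Fibrations,
weak equivalences and homotopy fibers are taken objectwise, as in the
projective model structure. A $G$-complex $X$ gives the diagram
$\uX(H)=X^H$. It is cofibrant, with one free cell for each orbit of
simplices. Continuous maps of diagrams $|\uX|\to|\uY|$ are the same as
$G$-maps $X\to Y$; see \cite{tD}.

A map of diagrams is a \emph{$D$-equivalence} if it is objectwise
bijective on $\pi_i$ for $0\leq i\leq D$ and all base points. We use two
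standard facts, proved by induction on cells.
\begin{enumerate}
\item[(D1)] If all $Z(H)$ are Kan complexes, every continuous map
$|\uX|\to|Z|$ is homotopic to a simplicial one.
\item[(D2)] If $A\to Z$ is a $D$-equivalence and $\dim X\leq D$, every
map $|\uX|\to|Z|$ lifts to $|A|$ up to homotopy.
\end{enumerate}
A space is \emph{$\pi$-finite} if it has finitely many components
(possibly none), and its homotopy groups are finite and vanish in high
degrees.

\section{The quadratic system of a $G$-complex}

For a fixed subspace $U$ with $\dim U\geq 2$ put $n=n_U=\dim U-1$ and
$L_U=H_n(S(U);\Z)\cong\Z$. An element $g\in G$ carries $(X_U,X'_U,L_U)$
to $(X_{gU},X'_{gU},L_{gU})$.

\begin{defn}\label{def:system}
The unknowns of $\Sigma(X)$ are the cochains
\begin{align*}
x_U&\in C^{n}(X_U,X'_U;L_U) &&(\dim U\geq 2),\\
y_U&\in C^{2n-1}(X_U,X'_U;L_U\otimes L_U) &&(U\text{ quadratic}).
\end{align*}
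The equations say that the families $x=(x_U)$ and $y=(y_U)$ are
$G$-invariant and that
\begin{equation}\label{eqn:system}
\delta x_U=0\quad(\dim U\geq 2),\qquad
\delta y_U=x_U\cup x_U\quad (U\text{ quadratic}).
\end{equation}
The set of solutions is $\Sol(X)$. Replacing $L_U$ by $L_U/NL_U$ gives
the finite set $\Sol_N(X)$ of solutions modulo $N$.
\end{defn}

After a choice of generators of the groups $L_U$, this is a finite
system of integer equations. It is preserved by the scaling
\begin{equation}\label{eqn:scaling}
(x,y)\longmapsto(\lambda x,\lambda^2y).
\end{equation}

The system has a classifying diagram. Let $F_U$ be the simplicial set
whose $r$-simplices are the solutions of (\ref{eqn:system}), for this
one $U$, in cochains on $\Delta^r$. Its base point is the zero solution.
If $U$ is not quadratic, $F_U$ is the standard model of $K(\Z,n)$. If
$U$ is quadratic, it is the pullback of the standard contractible
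fibration over $K(\Z,2n)$ along the cup square $K(\Z,n)\to K(\Z,2n)$.
For $\dim U\leq 1$ let $F_U$ be a point. Each $F_U$ is a Kan complex
with one vertex.

Put $F(H)=F_{V^H}$. A morphism $G/K\to G/H$ induces an injection
$g:V^H\to V^K$. If this is onto, let $F(H)\to F(K)$ be the isomorphism
induced by $g$ on coefficients. Otherwise let it be the constant map.
This defines a diagram $F$. Coefficients modulo $N$ give complexes
$F_{U,N}$, a diagram $F_N$ and a reduction map $F\to F_N$. On homotopy
groups, $F_U\to F_{U,N}$ is the reduction $\Z\to\Z/N$ in degree $n$, and
also in degree $2n-1$ if $U$ is quadratic. All other homotopy groups
vanish.

\begin{lem}\label{lem:classify}
Maps $\uX\to F$ correspond to equivariant families of based maps
$X_U/X'_U\to F_U$. This holds for simplicial maps, continuous maps and
homotopies. In particular, the sets of simplicial maps from $\uX$ to $F$
and to $F_N$ are $\Sol(X)$ and $\Sol_N(X)$.
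\end{lem}

\begin{proof}
Given $\phi:\uX\to F$, define $\phi_U$ on a simplex $\sigma$ with
$V_\sigma=U$ as the component of $\phi$ at $G/G_\sigma$, and let
$\phi_U$ be constant on $X'_U$. For a face $\tau$ of $\sigma$,
naturality with respect to $G/G_\sigma\to G/G_\tau$ says that the two
definitions on $\tau$ agree. Naturality with respect to isomorphisms of
orbits gives equivariance. The inverse construction restricts
$\phi_{V^H}$ to $X^H\subset X_{V^H}$.
\end{proof}

The sphere $Y$ has a canonical solution. For an $n$-simplex $\sigma$ of
$S(U)$, let $c_U(\sigma)\in L_U$ be the fundamental cycle in which
$\sigma$ has coefficient $+1$. This family is invariant. Since
$\dim Y_U=n$ and $\dim Y'_U<n$, the choice $x_U=c_U$, $y_U=0$ solves
$\Sigma(Y)$. Let $c:\uY\to F$ be the associated map.

\begin{lem}\label{lem:finite-fibers}
The homotopy fibers of $c$ have finitely many components and finite
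homotopy groups.
\end{lem}

\begin{proof}
For $\dim U\leq 1$ the fiber of $S(U)\to F_U$ has at most two points.
Otherwise this map multiplies $\pi_n\cong\Z$ by the number of
$n$-simplices of $S(U)$. This settles the case $n=1$. For $n\geq 2$ the
space $F_U$ is simply connected, is of finite type, and has the rational
cohomology of $S^n$. In the quadratic case this is seen from its
Sullivan model, which has generators $x,y$ with $dy=x^2$. So
$S(U)\to F_U$ is a rational equivalence, and Serre's theorem applies.
\end{proof}

\section{Finite models for the higher obstructions}

Fix $D\geq 2\dim V$ and put $k=D+2$. Recall that a simplicial set is
\emph{$k$-coskeletal} if every map to it from the $k$-skeleton of a
simplex extends uniquely to the simplex. The complexes $F_N(H)$ have
this property, because (\ref{eqn:system}) involves only faces of
dimension at most $2n$.

\begin{defn}\label{def:model}
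A \emph{finite model of height $D$} consists of an integer $N\geq 1$, a
fibration of diagrams $E\to F_N$, and a lift $e:\uY\to E$ of the
reduction of $c$, such that
\begin{enumerate}
\item[(M1)] each $E(H)$ is $k$-coskeletal and has finitely many
simplices in each dimension;
\item[(M2)] the map $(c,e):\uY\to M:=F\times_{F_N}E$ is a
$D$-equivalence.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:exists}
A finite model of height $D$ exists.
\end{prop}

\begin{proof}
Factor $c$ as $\uY\to A\to F$ by killing the homotopy groups of the
fibers above degree $D$ (the functorial Moore--Postnikov factorization).
The first map is a $D$-equivalence. The second has $\pi$-finite homotopy
fibers by Lemma~\ref{lem:finite-fibers}. By
Proposition~\ref{prop:descent} in Appendix~II it is, up to equivalence,
the pullback of a fibration $E''\to F_N$ with $\pi$-finite fibers. Since
$\uY$ is cofibrant, the resulting morphism $\uY\to E''$ over $F_N$ is
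represented by a strict map $e$. It satisfies (M2).

Next we choose a subdiagram $E'\subset E''$ which is finite in each
dimension. Suppose it has been chosen below dimension $r$. For each $H$
take the following $r$-simplices of $E''(H)$:
\begin{itemize}
\item the degeneracies of simplices already chosen, and the image of the
$r$-simplices of $Y^H$;
\item among the simplices with boundary in $E'(H)$, one representative
of each class under fiberwise homotopy relative to the boundary.
\end{itemize}
There are finitely many such classes. Indeed, the boundary and the image
in $F_N(H)$ range over finite sets, and $\pi_r$ of the fibers is finite.
Now add the images of all these simplices under the finitely many
morphisms of the orbit category. Their faces already lie in $E'$.

The usual deformation onto a minimal subfibration \cite[I.10]{GJ} only
needs each class to have at least one representative. It shows that
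$E'(H)$ is a fiberwise strong deformation retract of $E''(H)$. Hence
$E'\to F_N$ is a fibration and (M2) still holds.

Finally let $E=\operatorname{cosk}_kE'$, which maps to
$\operatorname{cosk}_kF_N=F_N$. Simplices of dimension at most $k$ are
unchanged, so both (M1) and (M2) hold. A horn $\Lambda^r_i\to E(H)$ with
$r\leq k+1$ comes from $E'(H)$, where the required filler exists. For
$r\geq k+2$ the horn contains the $k$-skeleton of $\Delta^r$, so fillers
exist uniquely in $E(H)$ and in $F_N(H)$. Thus $E\to F_N$ is a
fibration.
\end{proof}

This proof is not constructive. It does not have to be, since a finite
model can be recognized.

\begin{prop}\label{prop:find}
There is an algorithm which finds a finite model of height $D$ from $G$,
$Y$ and $D$.
\end{prop}

\begin{proof}
Triples $(N,E\to F_N,e)$ satisfying (M1) are finite objects and can be
enumerated. The fibration condition is a finite check, as only horns
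with $r\leq k+1$ matter. We describe a test which accepts such a triple,
in finite time, exactly when (M2) holds. Running all the tests in
parallel then finds a model, by Proposition~\ref{prop:exists}.

Fix $H$. The Kan complex $E(H)$ is finite in each dimension, so its
components and homotopy groups are computed directly from their
combinatorial definition. If $\dim V^H\leq 1$, then $M(H)=E(H)$ and
$Y^H$ has at most two points, so (M2) is a finite check.

Let $Y^H=S^n$ with $n\geq 1$, and take a vertex of it as base point. The
Kan complex $M(H)$ is a homotopy pullback, and $F(H)\to F_N(H)$ is onto
on all homotopy groups. Therefore $\pi_0M(H)=\pi_0E(H)$ and
\begin{equation}\label{eqn:pullback}
\pi_iM(H)=\pi_iF(H)\times_{\pi_iF_N(H)}\pi_iE(H)\qquad(i\geq 1).
\end{equation}
Check that $E(H)$ is connected with abelian fundamental group, as (M2)
requires. Then compute the finitely generated abelian groups
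(\ref{eqn:pullback}) for $i\leq D$. Representatives of generators are
found by search, since the class of a spherical simplex of $F(H)$ is
read from the value of $x$ or $y$ on it.

Check that $\pi_iM(H)$ is abstractly isomorphic to $\pi_i(S^n)$, which
is computable \cite{Bro}. A surjection between isomorphic finitely
generated abelian groups is bijective. So it remains to verify that each
generator comes from $\pi_i(Y^H)$. This is true exactly when it is
witnessed by a spherical simplex of $\mathrm{Ex}^\infty Y^H$ and a
homotopy in $\mathrm{Ex}^\infty M(H)$, where $\mathrm{Ex}^\infty$ is
Kan's fibrant replacement \cite[III.4]{GJ}. The simplices of both
complexes can be enumerated, and we search for these witnesses.
\end{proof}

\section{Evaluation of the total obstruction}

\subsection{The congruence condition}

Given $X$, find a finite model of height $D=\max\{\dim X,2\dim V\}$. Let
$R\subset\Sol_N(X)$ be the set of simplicial maps $\uX\to F_N$ which
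lift to $E$. There are finitely many simplicial maps $\uX\to E$, so $R$
is computable.

\begin{prop}\label{prop:total}
If $\Sigma(X)$ has an integer solution with residue in $R$, then there
is a $G$-map $X\to Y$. Conversely, for every $G$-map $f:X\to Y$ there is
an integer solution $(x,y)$ with residue in $R$ such that
$[x_U]=f^*[c_U]$ in $H^n(X_U;L_U)$ whenever $\dim U\geq 2$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:classify}, an integer solution together with a lift of
its residue to $E$ is the same as a simplicial map $\uX\to M$. By (M2)
and (D2) such a map lifts to $|\uY|$ up to homotopy. This gives a
$G$-map.

Conversely, by (D1) the composite $(c,e)\circ f$ is homotopic to a
simplicial map $\uX\to M$. Its first component is a solution with
residue in $R$. That component is homotopic to $c\circ f$, so
Lemma~\ref{lem:classify} gives the equality of classes.
\end{proof}

\subsection{From congruences to rational points}

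Let $p$ be a prime. Let $q_p$ be the norm form on the pure quaternions
of the quaternion algebra over $\Q$ ramified exactly at $p$ and
$\infty$. This ternary form can be found from $p$ by a search, computing
Hilbert symbols. It is positive definite, has square discriminant, and
is anisotropic at $p$ and at no other prime. By the Hasse--Minkowski
theorem \cite[Chapter~IV]{Ser}, it represents a rational number $t>0$ if
and only if $-t$ is not a square in $\Q_p$.

\begin{lem}\label{lem:robinson}
A rational number $z$ is $p$-integral if and only if the equation
\[
q_p(u_1,u_2,u_3)=p+p^4(p^3-1)z^6
\]
has a rational solution.
\end{lem}

\begin{proof}
Let $t>0$ be the right hand side. If $z$ is $p$-integral, then $t$ has
valuation $1$, so $-t$ is not a square in $\Q_p$. Otherwise
\[
-t=p^4z^6\,(1-p^3-p^{-3}z^{-6}).
\]
The last factor is congruent to $1$ modulo $p^3$, so $-t$ is a square,
also when $p=2$.
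\end{proof}

\begin{prop}\label{prop:rational}
From $\Sigma(X)$, $N$ and $R$ one can compute an integer polynomial
which has a rational zero if and only if $\Sigma(X)$ has an integer
solution with residue in $R$.
\end{prop}

\begin{proof}
Denote the scalar unknowns of $\Sigma(X)$ by $s_i$, and let the integers
$r_i$ represent an element of $R$. Suppose that a rational solution
satisfies
\begin{equation}\label{eqn:local}
(s_i-r_i)/N\ \text{ is $p$-integral for all $i$ and all primes }p\mid N.
\end{equation}
The denominators of the $s_i$ are prime to $N$, so they have a common
multiple $\lambda\equiv 1 \pmod N$. The scaling (\ref{eqn:scaling}) then
gives an integer solution with residue $(r_i)$. Conversely, every such
integer solution satisfies (\ref{eqn:local}).

By Lemma~\ref{lem:robinson}, condition (\ref{eqn:local}) is expressed by
polynomial equations in additional rational unknowns. Clear denominators
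in all the equations, add their squares, and take the product of the
resulting polynomials over the elements of $R$.
\end{proof}

\subsection{The linear case}

Let $\mathcal{Z}$ be the lattice of invariant families $x=(x_U)$ of
relative cocycles. Call a subgroup $\Gamma\subset\mathcal{Z}$
\emph{isotropic} if $[x_U]^2=0$ in $H^{2n}(X_U,X'_U;\Q)$ for every
$x\in\Gamma$ and every quadratic $U$.

\begin{prop}\label{prop:linear}
Given generators of an isotropic subgroup $\Gamma$, one can decide
whether $\Sigma(X)$ has an integer solution with $x\in\Gamma$ and with
residue in $R$.
\end{prop}

\begin{proof}
Write $x^2$ for the family $(x_U\cup x_U)$, indexed by the quadratic
$U$. Let $B$ be the lattice of coboundaries $\delta y$ of invariant
integer families $y$. Let $\overline B$ be the lattice of invariant
integer families having a nonzero multiple in $B$. The index
$[\overline B:B]$ is finite and computable. Put $m=N[\overline B:B]$.

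For $x\in\Gamma$, averaging a rational primitive of $x^2$ over $G$ shows
that $x^2\in\overline B$. So for $x,z\in\Gamma$,
\[
(x+mz)^2-x^2=m\bigl((x+z)^2-x^2-z^2\bigr)+m^2z^2
\in m\overline B\subset NB.
\]
Hence a solution $(x,y)$ gives a solution $(x+mz,y')$ with the same
residue modulo $N$. It is thus enough to try one $x$ from each coset of
$m\Gamma$ in $\Gamma$. For a given $x$ and a given residue, the
conditions on $y$ form a linear Diophantine system, which is decidable.
\end{proof}

\section{Encoding equations by $G$-complexes}\label{sec:encoding}

\begin{lem}\label{lem:forms}
From an integer polynomial $\psi$ one can compute integer quadratic
forms $Q_1,\ldots,Q_s$ in variables $z_0,\ldots,z_r$ with the following
properties. If $\psi$ has a rational zero, the forms have a common
integer zero with $z_0=1$. If they have a common integer zero with
$z_0\neq 0$, then $\psi$ has a rational zero.
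\end{lem}

\begin{proof}
Let $\widetilde\psi(w,t)$ be the homogenization of $\psi(t)$, and
consider the system
\[
\widetilde\psi(w,t)=0,\qquad w^2=1+a_1^2+a_2^2+a_3^2+a_4^2.
\]
A rational solution has $w\neq 0$ and gives the zero $t/w$ of $\psi$. A
rational zero of $\psi$ gives an integer solution, by Lagrange's four
square theorem. New variables for products reduce all degrees to at most
two, and change neither integer nor rational solvability. Finally,
homogenize each equation to degree two with a new variable $z_0$.
\end{proof}

\begin{prop}\label{prop:hard}
Let $Y^H=S^n$, where $n\geq 2$ is even. Suppose that $X_0$ is a
$G$-complex and $\iota:S^n\to X_0^H$ is a simplicial map such that
$\deg(f\circ\iota)\neq 0$ for every $G$-map $f:X_0\to Y$, while
$\deg(f\circ\iota)=1$ for some such $f$.

Then from an integer polynomial $\psi$ one can compute a $G$-complex $X$
which has a $G$-map to $Y$ if and only if $\psi$ has a rational zero.
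Moreover $\dim X\leq\max\{\dim X_0,2n\}$, and $X$ is free if $X_0$ is
free and $H$ is trivial.
\end{prop}

\begin{proof}
Let $Q_l=\sum_{a\leq b}q^l_{ab}z_az_b$ be the forms of
Lemma~\ref{lem:forms}. Following \cite{CKMVW}, take a wedge
$S_0\vee\cdots\vee S_r$ of $n$-spheres, with inclusions $\nu_a$. For
each $l$ attach a $2n$-cell along the sum of Whitehead products
$\sum q^l_{ab}[\nu_a,\nu_b]$. The attaching maps have explicit piecewise
linear representatives, so the resulting complex $K$ can be triangulated
effectively.

A map from the wedge to $S^n$ with degrees $z_0,\ldots,z_r$ sends the
$l$-th attaching class to $Q_l(z)[\mathrm{id},\mathrm{id}]$. For even
$n$ the class $[\mathrm{id},\mathrm{id}]$ has Hopf invariant $\pm 2$,
hence infinite order. So the map extends to $K$ if and only if all
$Q_l(z)$ vanish.

Let $X$ be the simplicial double mapping cylinder of
\[
X_0\longleftarrow G/H\times S_0\longrightarrow G/H\times K,
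\]
where the left map is $(gH,u)\mapsto g\iota(u)$. A $G$-map $X\to Y$
consists of a $G$-map $f:X_0\to Y$, a map $K\to Y^H$, and a homotopy in
$Y^H$ between the two induced maps on $S_0$. So it exists if and only if
the forms have a common integer zero with $z_0=\deg(f\circ\iota)$ for
some $f$. Lemma~\ref{lem:forms} completes the proof.
\end{proof}

\section{Summary of proofs of main results}\label{sec:summary}

\noindent{\bf Proof of Theorem~\ref{thm:dioph}.}
Part (a) follows from Propositions~\ref{prop:find} and \ref{prop:total}.
Part (b) then follows from Proposition~\ref{prop:rational}.
\hfill$\square$

\medskip\noindent{\bf Proof of Theorem~\ref{thm:main}.}
Both problems reduce to $\HQ$ by Theorem~\ref{thm:dioph}(b).

(a) Suppose that $U=V^H$ is rigid and quadratic. By
Proposition~\ref{prop:rigid} in Appendix~I, every $G$-map $Y\to Y$ has
nonzero degree on $S(U)$. So Proposition~\ref{prop:hard} applies to
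$X_0=Y$ and the inclusion of $S(U)$. It reduces $\HQ$ to $\BU(G,V)$.

Suppose that no quadratic fixed subspace is rigid. Composing the maps
given by Proposition~\ref{prop:rigid}, we obtain a $G$-map $h:Y\to Y$
which has degree zero on $S(U)$ for every quadratic $U$. Let
$\Gamma\subset\mathcal{Z}$ consist of all $x$ such that $[x_U]=0$ in the
absolute group $H^n(X_U;\Q)$ for every quadratic $U$. This subgroup is
computable by linear algebra. It is isotropic, since the product of two
classes in $H^n(X_U,X'_U;\Q)$ depends on the first one only through its
image in $H^n(X_U;\Q)$.

If a $G$-map $f:X\to Y$ exists, Proposition~\ref{prop:total} applied to
$h\circ f$ gives a solution with $x\in\Gamma$ and residue in $R$.
Conversely, any such solution gives a $G$-map. So
Proposition~\ref{prop:linear} decides the problem.

(b) Suppose that $V$ is rigid and quadratic. Take $X_0=E_mG\times Y$
with $m$ as in Proposition~\ref{prop:free}, and let $\iota$ be the
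inclusion of a fiber $\{v\}\times Y$. The projection to $Y$ has degree
one on it. So Proposition~\ref{prop:hard} applies with $H$ trivial, and
it produces free complexes.

If $V$ is quadratic but not rigid, then by Proposition~\ref{prop:rigid}
and Lemma~\ref{lem:nilpotent} every free $G$-complex maps to $Y$. If $V$
is not quadratic and $X$ is free, then $X_U$ is empty for all quadratic
$U$. So Proposition~\ref{prop:linear} applies with $\Gamma=\mathcal{Z}$.
\hfill$\square$

\medskip\noindent{\bf Proof of Theorem~\ref{thm:index}.}
Odd self-maps of $S^n$ have odd degree. So for even $n$,
Proposition~\ref{prop:hard} applies to $X_0=S^n$ and produces free
complexes of dimension at most $2n$. Theorem~\ref{thm:dioph}(b) gives
the opposite reduction, uniformly in $n$. Since $\ind X\leq\dim X$, an
algorithm for $\HQ$ would compute the index. Conversely, computing the
index decides whether $\ind X\leq 2$.
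\hfill$\square$

\medskip\noindent{\bf Proof of Corollary~\ref{cor:dihedral}.}
For even $j$ all fixed subspaces of $W^{\oplus j}$ have even dimension.
For odd $j$ the module itself is quadratic, and it is rigid by
Example~\ref{ex:pgroup}. So the first assertion follows from
Theorem~\ref{thm:main}.

The action on $X=S^d\times S^d$ is free outside the union $T$ of the
diagonal and the antidiagonal. Hence the only pairs $(X_U,X'_U)$ with
$X_U\neq X'_U$ are $(X,T)$ and two copies of $(S^d,\emptyset)$. Let
$n\geq 2$ be even. Squares of $n$-dimensional classes vanish on $S^d$,
and they vanish on $(X,T)$ if $n>d$. For $n\leq d$ the exact sequence of
the pair gives $H^n(X,T;\Q)=0$. Here, if $n=d$, we use that $d$ is even,
so that the two spheres have the independent homology classes $(1,1)$
and $(1,-1)$. Thus $\mathcal{Z}$ is always isotropic, and
Proposition~\ref{prop:linear} applies uniformly in $d$ and $j$.
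\hfill$\square$

\section{Appendix I: Degrees of equivariant self-maps}

For a $G$-map $f:Y\to Y$ and a fixed subspace $U$, let $\deg_Uf$ be the
degree of $f$ on the reduced homology of $S(U)$. It equals $1$ if $U=0$.
If a $p$-subgroup $P$ preserves $U$, then
\begin{equation}\label{eqn:congruence}
\deg_Uf\equiv\pm\deg_{U^P}f\pmod p.
\end{equation}
Indeed, up to sign these degrees are reduced Lefschetz numbers. For an
equivariant cellular approximation of $f$, each nontrivial $P$-orbit of
cells contributes a multiple of $p$ to the trace.

\begin{prop}\label{prop:rigid}
A fixed subspace $U$ with $\dim U\geq 2$ is rigid if and only if
$\deg_Uf\neq 0$ for every $G$-map $f:Y\to Y$.
\end{prop}

\begin{proof}
If $U_{(p)}$ is zero, or is a line reversed by an element of $G$, then
$\deg_{U_{(p)}}f=\pm 1$. By (\ref{eqn:congruence}), $\deg_Uf$ is prime
to $p$.

For the converse we need two observations. First, every $G$-map from an
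invariant subcomplex of $Y$ to $Y$ extends to $Y$. This is because a
simplex $\sigma$ has to be mapped to the sphere $Y^{G_\sigma}$, whose
dimension is at least $\dim\sigma$.

Second, let $U'$ be a fixed subspace of dimension at least two, let $H$
be its pointwise stabilizer, and put $w(U')=[G_{U'}:H]$. Then the degree
of a $G$-map on $S(U')$ can be changed by any multiple of $w(U')$. To
see this, take a top simplex $\sigma$ of $S(U')$. It spans $U'$, so its
stabilizer is $H$ and exactly $w(U')$ of its translates lie in $S(U')$.
Modify the map inside $\sigma$ by an element $a$ of
$\pi_{\dim\sigma}S(U')=\Z$, and equivariantly on the translates. Keep it
on the rest of $G\cdot S(U')$, and extend to $Y$. Each translate in
$S(U')$ adds $a$ to the degree, since a group element acts in the same
way on the orientations of source and target.

Suppose now that $U$ is not rigid, and let $p$ be a prime. If
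$\dim U_{(p)}\geq 2$, then $w(U_{(p)})$ is prime to $p$, because a Sylow
$p$-subgroup of the setwise stabilizer acts trivially on $U_{(p)}$. So
the identity can be modified to have degree divisible by $p$ on
$S(U_{(p)})$. Otherwise $S(U_{(p)})=\{v,-v\}$ with $-v\notin Gv$. Then
the $G$-map $\pm gv\mapsto gv$ extends to $Y$ and has degree zero on
this sphere. In both cases (\ref{eqn:congruence}) gives a map $f_p$ with
$p\mid\deg_Uf_p$. A suitable composition of such maps has degree
divisible by $w(U)$ on $S(U)$, and the second observation changes this
degree to zero.
\end{proof}

\begin{lem}\label{lem:nilpotent}
Let $\dim V\geq 2$ and let $Z$ be a free $G$-complex. If a $G$-map
$\phi:Z\times Y\to Y$ has degree zero on every fiber $\{z\}\times Y$,
then there is a $G$-map $Z\to Y$.
\end{lem}

\begin{proof}
Let $f$ be a $G$-map from the $i$-skeleton of $Z$ to $Y$, and put
$f'(z)=\phi(z,f(z))$. Let $\sigma$ be an $(i+1)$-simplex and
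$z_0\in\sigma$. On $\partial\sigma$ the map $f'$ is homotopic to
$z\mapsto\phi(z_0,f(z))$, which is null-homotopic because
$\phi(z_0,\cdot)$ is. So $f'$ extends equivariantly to the
$(i+1)$-skeleton, and the lemma follows by induction.
\end{proof}

Let $E_mG$ be the join of $m+1$ copies of $G$. It is an
$(m-1)$-connected free $G$-complex.

\begin{prop}\label{prop:free}
If $V$ is rigid and $\dim V\geq 3$, then there is an $m\geq 1$ such that
every $G$-map $E_mG\times Y\to Y$ has nonzero degree on the fibers.
\end{prop}

\begin{proof}
Suppose not. By Lemma~\ref{lem:nilpotent} every $E_mG$ has a $G$-map to
$Y$. Let $EG$ be a contractible free $G$-$CW$-complex with finite
skeleta $Z_m$. Each $Z_m$ maps to $E_mG$, and hence to $Y$.

Let $T_m$ be the nonempty set of $G$-homotopy classes of maps $Z_m\to Y$
which extend to $Z_{m+1}$. It is finite. Indeed, for $1\leq i\leq m$,
two maps on $Z_{m+1}$ which agree on $Z_{i-1}$ have a difference class
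in the finite group $H^i(G;\pi_iY)$, and they are homotopic on $Z_i$ if
it vanishes. So by induction on $i$ there are finitely many classes of
restrictions to $Z_i$. The inverse limit of the sets $T_m$ is therefore
nonempty, and the homotopy extension property gives a $G$-map $EG\to Y$.

For a Sylow $p$-subgroup $P$ of $G$ we have $V_{(p)}=V^P$. By rigidity
we can choose $p$ so that $Y^P$ is empty, or $Y^P=\{v,-v\}$ with $gv=-v$
for some $g$. In the second case $P$ and $gPg^{-1}$ are Sylow subgroups
of $G_v$. Multiplying $g$ by an element of $G_v$, we may assume that $g$
normalizes $P$. In either case no component of $Y^P$ is invariant under
$N_G(P)$.

The generalized Sullivan conjecture, proved in \cite{Car,Lan}, states
that for a finite $p$-group $P$ and a finite $P$-complex $Y$ the natural
map
\[
(Y^P)^\wedge_p\longrightarrow\Map_P(EP,Y^\wedge_p)
\]
is a weak equivalence. Here $(\cdot)^\wedge_p$ is the Bousfield--Kan
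completion, which preserves $\pi_0$. With $EP=EG$ this map is
$N_G(P)$-equivariant. The composite $EG\to Y\to Y^\wedge_p$ is an
$N_G(P)$-fixed point of its target. So $Y^P$ has an invariant component,
a contradiction.
\end{proof}

\section{Appendix II: Descent of fibrations with $\pi$-finite fibers}

In this section $N$ runs through the factorials, so that the diagrams
$F_N$ form a tower under $F$. The first lemma says that this tower is
objectwise the profinite completion of $F$; compare \cite{AM}.

\begin{lem}\label{lem:profinite}
For every fixed subspace $U$ and every $\pi$-finite space $T$, the map
\[
\hocolim_N\Map(F_{U,N},T)\longrightarrow\Map(F_U,T)
\]
is a weak equivalence.
\end{lem}

\begin{proof}
We may assume $\dim U\geq 2$. The homotopy fiber $\Phi_N$ of
$F_U\to F_{U,N}$ is connected. Its homotopy groups are $N\Z$ in degree
$n$ and, for quadratic $U$, in degree $2n-1$.

The mod $p$ cohomology of $K(\Z,i)$ is generated by the fundamental
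class under products and Steenrod operations. So multiplication by $p$
on $K(\Z,i)$ induces zero in reduced mod $p$ cohomology. The Serre
spectral sequence now gives $\colim_N\widetilde H^*(\Phi_N;C)=0$ for
$C=\Z/p$. Exact sequences extend this to all finite abelian groups $C$.
As each group $\widetilde H^b(\Phi_N;C)$ is finite, it maps to zero at
some later stage. Passing to the colimit in the Serre spectral sequences
of $F_U\to F_{U,N}$, we obtain
\begin{equation}\label{eqn:good}
\colim_NH^*(F_{U,N};C)\cong H^*(F_U;C)
\end{equation}
for every local system $C$ of finite abelian groups defined at some
stage.

We may assume $T$ connected, and we use induction on its Postnikov
tower. If $T=K(\pi,1)$, then for connected $Z$ the space $\Map(Z,T)$ is
the homotopy quotient of $\mathrm{Hom}(\pi_1Z,\pi)$ by $\pi$. The claim
follows since $\mathrm{Hom}(\Z,\pi)=\colim_N\mathrm{Hom}(\Z/N,\pi)$ for
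finite $\pi$.

For $i\geq 2$, consider the lifts of a map $Z\to T_{i-1}$ to the next
Postnikov stage $T_i$. The space of lifts is nonempty exactly when the
$k$-invariant pulls back to zero in $H^{i+1}(Z;\pi_iT)$. In that case
its homotopy groups are $H^{i-a}(Z;\pi_iT)$, $a\geq 0$. Every map
$F_U\to T_{i-1}$ comes from a finite stage, by induction. By
(\ref{eqn:good}), the comparison map is an equivalence on the spaces of
lifts over it. This proves the inductive step.
\end{proof}

To pass from spaces to diagrams we use the language of
$\infty$-categories \cite{Lur}. Let $I$ be the opposite of the orbit
category and $\mathcal{S}$ the $\infty$-category of spaces. The
projective model structure on diagrams presents
$\mathrm{Fun}(I,\mathcal{S})$ \cite[Proposition~4.2.4.4]{Lur}.

\begin{prop}\label{prop:descent}
Let $A\to F$ be a map of diagrams with $\pi$-finite homotopy fibers.
Then there are an integer $N$ and a fibration $E\to F_N$ with
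$\pi$-finite fibers such that $A$ is weakly equivalent over $F$ to
$F\times_{F_N}E$.
\end{prop}

\begin{proof}
Choose $D$ so that all the fibers are $D$-truncated, that is, have no
homotopy above degree $D$. For a diagram $Z$ of connected spaces let
\[
\mathcal{D}(Z)\subset I\times_{\mathcal{S}}
\mathrm{Fun}(\Delta^1,\mathcal{S})
\]
be the full subcategory of pairs $(i,B\to Z(i))$ in which the homotopy
fiber is $\pi$-finite and $D$-truncated. Sections of
$\mathcal{D}(Z)\to I$ are precisely the maps of diagrams to $Z$ with
such fibers.

Consider objects $(i,B)$ and $(i',B')$ with fibers $T$ and $T'$. The
space of morphisms between them over $\alpha:i\to i'$ is
\begin{equation}\label{eqn:morphisms}
\Map_{Z(i)}\bigl(B,Z(\alpha)^*B'\bigr).
\end{equation}
This is the space of sections of a fibration over $Z(i)$ with fiber
$\Map(T,T')$, so it is $D$-truncated.

Pullback defines a functor $\colim_N\mathcal{D}(F_N)\to\mathcal{D}(F)$
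over $I$, and we claim that it is an equivalence. Fibrations with a
$\pi$-finite fiber $T$ are classified by maps to the $\pi$-finite space
$B\!\Aut(T)$. So the functor is essentially surjective by
Lemma~\ref{lem:profinite}. Next, let $\Omega'\to\Omega$ be the universal
fibration with fiber $\Map(T,T')$ over
$\Omega=B\!\Aut(T)\times B\!\Aut(T')$. Both spaces are $\pi$-finite, and
(\ref{eqn:morphisms}) is the homotopy fiber of
\[
\Map(Z(i),\Omega')\longrightarrow\Map(Z(i),\Omega)
\]
over the classifying map of the two fibrations. Sequential homotopy
colimits commute with homotopy fibers. So Lemma~\ref{lem:profinite} also
shows that the functor is fully faithful, which proves the claim.

An $\infty$-category with $D$-truncated mapping spaces is equivalent to
a $(D+2)$-coskeletal one \cite[Section~2.3.4]{Lur}. Hence the space of
functors from $I$ to $\mathcal{D}(F)$, or to any $\mathcal{D}(F_N)$,
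does not change when the nerve of $I$ is replaced by its
$(D+3)$-skeleton. This skeleton is a finite simplicial set, because $I$
is a finite category. So the space of functors out of it commutes with
sequential colimits, and
\[
\hocolim_N\Map(I,\mathcal{D}(F_N))\simeq\Map(I,\mathcal{D}(F)).
\]
Taking homotopy fibers over the identity in $\Map(I,I)$ gives the same
statement for sections. Thus the section $A\to F$ comes from some
$\mathcal{D}(F_N)$. We represent the corresponding map to $F_N$ by a
fibration of strict diagrams $E\to F_N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~Artin, B.~Mazur. \emph{Etale Homotopy}. Lecture Notes in
Math.\ 100, Springer, 1969.

\bibitem{AKS} S.~Avvakumov, R.~Karasev, A.~Skopenkov. Stronger
counterexamples to the topological Tverberg conjecture.
\emph{Combinatorica} 43 (2023).

\bibitem{AK} S.~Avvakumov, S.~Kudrya. Vanishing of all equivariant
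obstructions and the mapping degree. \emph{Discrete Comput.\ Geom.} 66
(2021).

\bibitem{BFHZ} P.~V.~M.~Blagojevi\'c, F.~Frick, A.~Haase, G.~M.~Ziegler.
Topology of the Gr\"unbaum--Hadwiger--Ramos hyperplane mass partition
problem. \emph{Trans.\ Amer.\ Math.\ Soc.} 370 (2018), 6795--6824.

\bibitem{Bro} E.~H.~Brown. Finite computability of Postnikov complexes.
\emph{Ann.\ of Math.} 65 (1957), 1--20.

\bibitem{BDK} V.~Bui, H.~R.~Daneshpajouh, R.~Karasev. The mapping index
through the lens of the cross-index. arXiv:2605.12909.

\bibitem{CKMVW} M.~\v Cadek, M.~Kr\v c\'al, J.~Matou\v sek,
L.~Vok\v r\'inek, U.~Wagner. Extendability of continuous maps is
undecidable. \emph{Discrete Comput.\ Geom.} 51 (2014), 24--66.

\bibitem{CKV} M.~\v Cadek, M.~Kr\v c\'al, L.~Vok\v r\'inek. Algorithmic
solvability of the lifting-extension problem. \emph{Discrete Comput.\
Geom.} 57 (2017), 915--965.

\bibitem{Car} G.~Carlsson. Equivariant stable homotopy and Sullivan's
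conjecture. \emph{Invent.\ Math.} 103 (1991), 497--525.

\bibitem{Cso} P.~Csorba. Homotopy types of box complexes.
\emph{Combinatorica} 27 (2007), 669--682.

\bibitem{tD} T.~tom Dieck. \emph{Transformation Groups}. De Gruyter,
1987.

\bibitem{Fri} F.~Frick. Counterexamples to the Ramos conjecture for two
hyperplanes. arXiv:2609.26723.

\bibitem{GJ} P.~Goerss, J.~F.~Jardine. \emph{Simplicial Homotopy
Theory}. Birkh\"auser, 1999.

\bibitem{Lan} J.~Lannes. Sur les espaces fonctionnels dont la source est
le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire. \emph{Publ.\
Math.\ IH\'ES} 75 (1992), 135--244.

\bibitem{Lur} J.~Lurie. \emph{Higher Topos Theory}. Princeton University
Press, 2009.

\bibitem{Man} F.~Manin. Rational homotopy type and computability.
\emph{Found.\ Comput.\ Math.} 23 (2023).

\bibitem{Mat} J.~Matou\v sek. \emph{Using the Borsuk--Ulam Theorem}.
Springer, 2003.

\bibitem{Rob} J.~Robinson. Definability and decision problems in
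arithmetic. \emph{J.\ Symbolic Logic} 14 (1949), 98--114.

\bibitem{Ser} J.-P.~Serre. \emph{A Course in Arithmetic}. Springer,
1973.

\bibitem{Sob} P.~Sober\'on. Four hyperplanes do not always equipartition
a mass in $\mathbb{R}^4$. arXiv:2608.23312.

\bibitem{Vok} L.~Vok\v r\'inek. Decidability of the extension problem
for maps into odd-dimensional spheres. \emph{Discrete Comput.\ Geom.} 57
(2017), 1--11.

\bibitem{Z} R.~T.~\v Zivaljevi\'c. Computational topology of
equipartitions by hyperplanes. arXiv:1111.1608.

\end{thebibliography}

\end{document}
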